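\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{rem}{Remark}[section]

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\arccot}{\operatorname{arccot}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dbar}{\overline{\partial}}

\numberwithin{equation}{section}

\begin{document}

\title{Singularities of minimizing maps in $W^{1,2}(B^4;S^2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine all energy minimizing maps from $\RR^4$ into $S^2$. Up to isometries, there are exactly two nonconstant tangent maps: the cylinder over $x/|x|$ and the cone over the Hopf fibration. It follows that the singular set of a minimizer in a four-dimensional domain is a disjoint union of embedded curves and of points of Hopf invariant $\pm 1$, and that its components are uniformly separated. In particular, the crossings allowed by the theorem of Hardt-Lin never occur. The main tool is the sharp inequality $\int \sin^4\varphi\, |\nabla u|^2 \le 2 \int |\nabla\varphi|^2$, which holds for minimizers in every dimension.
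\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Let $\Omega \subset \RR^N$ be an open set, where $N \ge 3$. We call $u \in W^{1,2}_\loc(\Omega;S^2)$ a \emph{minimizer} if
\begin{equation}\label{1.1}
\int_U |\nabla u|^2 \le \int_U |\nabla v|^2
\end{equation}
for every open set $U \Subset \Omega$ and every $v \in W^{1,2}_\loc(\Omega;S^2)$ which agrees with $u$ outside a compact subset of $U$. Schoen-Uhlenbeck~\cite{SU82} proved that a minimizer is smooth outside a relatively closed set $S(u)$ of dimension at most $N-3$. Near a point $x_0 \in S(u)$, it is described by its \emph{tangent maps}, the limits of $u(x_0 + rx)$ along sequences $r \to 0$. These are nonconstant minimizers in $\RR^N$ which are \emph{homogeneous}, in the sense that they only depend on $x/|x|$. We say that two maps are \emph{equivalent} if they differ by isometries of $\RR^N$ and of $S^2$.

In dimension three, singularities are completely understood:

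\begin{thm}[Brezis-Coron-Lieb~\cite{BCL}]\label{thmBCL}
Every nonconstant homogeneous minimizer in $\RR^3$ is equivalent to $x/|x|$.
\end{thm}

\begin{thm}[Almgren-Lieb~\cite{AL}]\label{thmAL}
Every nonconstant minimizer in $\RR^3$ is equivalent to $x/|x|$. Moreover, there is a universal constant $c > 0$ such that two distinct singular points $x, y$ of a minimizer in $\Omega \subset \RR^3$ satisfy $|x-y| \ge c \dist(x,\partial\Omega)$.
\end{thm}

In particular, each singularity has degree $\pm 1$. It is therefore seen by the distributional Jacobian, which is also the only obstruction to the strong approximation by smooth maps; see \cite{Bet,BCDH,PVS}.

\medskip
In dimension four, the Jacobian is a current of dimension one, and it no longer sees every singularity. Indeed, write $x = (x',x_4) \in \RR^3 \times \RR$ or $x = (z,w) \in \CC^2$, and let
\[
h(z,w) = \big(|z|^2 - |w|^2,\, 2 z \overline w\big) \in \RR \times \CC = \RR^3
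\]
be the Hopf map. Then both
\begin{equation}\label{1.2}
v_*(x) = \frac{x'}{|x'|} \qquad \text{and} \qquad v_0(x) = \frac{h(x)}{|x|^2}
\end{equation}
are minimizers; for $v_0$ this is due to Coron-Gulliver~\cite{CG}. The Jacobian of $v_*$ is carried by a line, whereas that of $v_0$ vanishes. For a general minimizer, the following is known:

\begin{thm}[Hardt-Lin~\cite{HL}]\label{thmHL}
The singular set of a minimizer in $\Omega \subset \RR^4$ is locally the union of a finite set and of finitely many H\"older continuous curves having at most finitely many crossings.
\end{thm}

These curves are rectifiable and of locally finite length, by the work of Simon~\cite{Sim95} and Naber-Valtorta~\cite{NV}. Theorem~\ref{thmHL} does not say whether crossings really occur, nor what $u$ looks like at the exceptional points. Both questions call for a four-dimensional version of Theorem~\ref{thmBCL}, and this is our main result:

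\begin{thm}\label{thmA}
A nonconstant homogeneous map from $\RR^4$ into $S^2$ is a minimizer if, and only if, it is equivalent to $v_*$ or to $v_0$.
\end{thm}

No regularity is assumed on the unit sphere. We can also drop homogeneity, and then one more family appears. Given $a \in \RR^3$, let
\begin{equation}\label{1.3}
v_a(x) = \frac{h(x) - a}{|h(x) - a|}.
\end{equation}
If $a \ne 0$, this map is singular along a round circle of radius $|a|^{1/2}$.

\begin{thm}\label{thmB}
A nonconstant map from $\RR^4$ into $S^2$ is a minimizer if, and only if, it is equivalent to $v_*$ or to $v_a$ for some $a \in \RR^3$.
\end{thm}

From these two statements we deduce that singular curves never cross, and we obtain the counterpart of the estimate of Almgren-Lieb:

\begin{thm}\label{thmC}
Let $u$ be a minimizer in $\Omega \subset \RR^4$. Then $S(u)$ is the disjoint union of
\begin{itemize}
\item[$(i)$] a relatively closed topological submanifold of dimension one, without boundary, along which all tangent maps are equivalent to $v_*$;
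\item[$(ii)$] a set of isolated points, at which all tangent maps are equivalent to $v_0$.
\end{itemize}
Moreover, there is a universal constant $c > 0$ such that if $x$ and $y$ lie in different connected components of $S(u)$, then
\begin{equation}\label{1.4}
|x - y| \ge c \dist(x,\partial\Omega).
\end{equation}
\end{thm}

For instance, if $u$ minimizes the energy in $B^4$ with smooth boundary values, then $S(u)$ is compact by \cite{SU83}. It thus consists of finitely many disjoint simple closed curves and of finitely many points of Hopf invariant $\pm 1$. The maps $v_a$ show that a curve can shrink to such a point.

In higher dimensions, Theorem~\ref{thmBCL} identifies the tangent maps on the top stratum of the singular set. Theorem~\ref{thmA} identifies them on the next one:

\begin{cor}\label{corD}
Let $u$ be a minimizer in $\Omega \subset \RR^N$, where $N \ge 5$. Outside a set of Hausdorff dimension at most $N-5$, every point of $S(u)$ has a tangent map equivalent to $v_*(x_1,\dots,x_4)$ or to $v_0(x_1,\dots,x_4)$.
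\end{cor}

For minimizers with values into $S^k$, the usual tool to exclude tangent maps is the stability inequality $\frac{k-2}{k} \int \varphi^2 |\nabla u|^2 \le \int |\nabla\varphi|^2$ of Schoen-Uhlenbeck~\cite{SU84}. It is void when $k = 2$. We prove the following nonlinear substitute:

\begin{thm}\label{thmE}
Let $u$ be a minimizer in $\Omega \subset \RR^N$. Then, for every $\varphi \in W^{1,2}(\Omega)$ with compact support,
\begin{equation}\label{1.5}
\int_\Omega \sin^4\varphi \, |\nabla u|^2 \le 2 \int_\Omega |\nabla\varphi|^2.
\end{equation}
\end{thm}

Inequality \eqref{1.5} comes from projecting onto $S^2$ from a random center. This device was used by Hardt-Kinderlehrer-Lin~\cite{HKL} to bound the energy of minimizers, and averages of projections also appear in \cite{CG}. What matters here is that, for a suitable law of the center, nothing is lost: equality holds for $u = x/|x|$ and $\varphi = \arccot{(|x|/\eps)}$ in $\RR^3$.

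\bigskip
Let us describe how Theorem~\ref{thmE} leads to Theorem~\ref{thmA}. Suppose that a homogeneous minimizer is singular along two rays. We take $\varphi = \arctan{(\eps\eta)}$, where $\eta$ is essentially the potential of a charge spread along these rays. Since \eqref{1.5} is sharp for $x/|x|$, the terms of order $\eps$ cancel. The terms of order $\eps^2$ only involve the angle between the rays, and they have the right sign only if the rays are opposite. In that case, a second test function shows that the map is equivalent to $v_*$.

If the origin is the only singular point, then the second variation shows that the map factors through the Hopf fibration. This step is not new; see \cite{BBBR,Chen,Riv} for the computation and \cite{BW} for the factorization. We then conclude because \eqref{1.5} is sharp for $v_0$ as well. Minimizing tangent maps into complex projective spaces are the subject of a recent preprint of Gianocca-Guerra-Ziener~\cite{GGZ}, which may overlap with this case, and we claim no priority for it.

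In the next section we collect the facts about minimizers that we need. Theorem~\ref{thmE} is established in Section~\ref{sec3}, and it is applied to homogeneous minimizers in Sections~\ref{sec4} and \ref{sec5}. Sections~\ref{sec6} and \ref{sec7} contain the additional tools for Theorem~\ref{thmB}. Theorems~\ref{thmA}, \ref{thmB} and \ref{thmC} are proved in Sections~\ref{sec8}--\ref{sec10}.

\section{The singular set of a minimizer}\label{sec2}

Given a minimizer $u$, let
\[
\Theta_u(x,r) = r^{2-N} \int_{B_r(x)} |\nabla u|^2.
\]
The following properties are due to Schoen-Uhlenbeck~\cite{SU82} and Luckhaus~\cite{Luc}; see also \cite[Chapters~2 and 3]{Sim96}.
\begin{itemize}
\item[$(P_1)$] For every $e \in \RR^N$, the vector field $|\nabla u|^2 e - 2\, \partial_e u \cdot \nabla u$ is divergence free in the sense of distributions. The function $\Theta_u(x,\cdot)$ is nondecreasing, and it is constant only if $u$ is homogeneous about $x$.
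\item[$(P_2)$] A sequence of minimizers with locally bounded energies has a subsequence which converges strongly in $W^{1,2}_\loc$ to a minimizer $u$. On each compact set which does not meet $S(u)$, the maps of this subsequence are eventually smooth and converge smoothly.
\item[$(P_3)$] Tangent maps at singular points exist, and they are nonconstant homogeneous minimizers. If a minimizer in $\RR^N$ does not depend on $x_N$, then it defines a minimizer in $\RR^{N-1}$.
\item[$(P_4)$] The set of singular points at which no tangent map is invariant under a space of translations of dimension $j+1$ has Hausdorff dimension at most $j$.
\end{itemize}

We also rely on the local statement behind Theorem~\ref{thmHL}:

\begin{thm}[Hardt-Lin~\cite{HL}; see also Mi\'skiewicz~\cite{Mis}]\label{thm2.1}
Let $u$ be a minimizer in $\Omega \subset \RR^4$. If $u$ has a tangent map equivalent to $v_*$ at $x_0$, then some neighborhood of $x_0$ in $S(u)$ is an embedded open arc.
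\end{thm}

If $u$ is a homogeneous minimizer in $\RR^4$, we write $u(x) = \omega(x/|x|)$ with $\omega : S^3 \to S^2$, and we set $S(\omega) = S(u) \cap S^3$. We denote by $\theta_p$ the geodesic distance to $p$ in $S^3$, and by $D_r(p)$ the geodesic ball $\{\theta_p < r\}$.

\begin{lemma}\label{lemma2.1}
Let $u(x) = \omega(x/|x|)$ be a minimizer in $\RR^4$. Then $S(\omega)$ is finite. For every $p \in S(\omega)$ and every $r > 0$ sufficiently small, $\omega$ has degree $\pm 1$ on $\partial D_r(p)$ and
\begin{equation}\label{2.1}
\int_{D_r(p)} |\nabla\omega|^2 \ge 8\pi \sin r.
\end{equation}
\end{lemma}

\begin{proof}
The map $u_r(x) = u(p + rx)$ satisfies $(p + rx) \cdot \nabla u_r = 0$. Hence every tangent map at $p$ is invariant in the direction of $p$. By $(P_3)$ and Theorem~\ref{thmBCL}, it is equivalent to $v_*$, with axis $\RR p$. As $r \to 0$, the surfaces $(\partial D_r(p) - p)/r$ converge to the unit sphere of $p^\perp$. It follows from $(P_2)$ that, for every small $r$, the map $\omega$ is smooth near $\partial D_r(p)$ and has degree $\pm 1$ there. In particular, $p$ is isolated in the compact set $S(\omega)$.

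The energy of $u$ in $A_r = \{ s\sigma \ ;\ |s - 1| < r,\ \sigma \in D_r(p) \}$ equals $2r \int_{D_r(p)} |\nabla\omega|^2$. The sets $(A_r - p)/r$ converge to a cylinder $B^3 \times (-1,1)$, in which the tangent maps have energy $16\pi$. By strong convergence,
\begin{equation}\label{2.2}
\lim_{r \to 0} \frac{1}{r} \int_{D_r(p)} |\nabla\omega|^2 = 8\pi.
\end{equation}

Since $\omega$ is harmonic, the tensor $|\nabla\omega|^2 \mathrm{Id} - 2\, d\omega^* d\omega$ is divergence free in $S^3 \setminus S(\omega)$; its trace is $|\nabla\omega|^2$. We apply it to the field $X = \sin\theta_p \nabla\theta_p$, for which $\nabla X = \cos\theta_p\, \mathrm{Id}$, and we integrate over $D_r(p) \setminus D_\delta(p)$. As $|\nabla\omega|^2$ is integrable, the term on $\partial D_\delta(p)$ tends to $0$ along a sequence $\delta \to 0$. For small $r$ we get
\[
I(r) := \int_{D_r(p)} \cos\theta_p\, |\nabla\omega|^2 = \sin r \int_{\partial D_r(p)} \big( |\nabla\omega|^2 - 2 |\partial_\nu\omega|^2 \big) \le \tan r \; I'(r).
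\]
Thus $I(r)/\sin r$ is nondecreasing, and \eqref{2.1} follows from \eqref{2.2}.
\end{proof}

\section{An averaging argument}\label{sec3}

Given $y \in \RR^3$, let $\hat y \in S^3$ be its image by the inverse stereographic projection, so that
\begin{equation}\label{3.1}
|\hat y - \hat a|^2 = \frac{4 |y-a|^2}{(1 + |y|^2)(1 + |a|^2)}.
\end{equation}
Let $d\mu(a) = \frac{4}{\pi^2} (1 + |a|^2)^{-3}\, da$ be the probability measure on $\RR^3$ under which $\hat a$ is uniformly distributed. We write $\Pi(y) = y/|y|$.

\begin{lemma}\label{lemma3.1}
For every $y, \xi \in \RR^3$,
\begin{equation}\label{3.2}
\int_{\RR^3} |D\Pi(y-a)\xi|^2 \, d\mu(a) = \frac{(2 + |y|^2)|\xi|^2 - (y \cdot \xi)^2}{(1 + |y|^2)^2}.
\end{equation}
\end{lemma}

\begin{proof}
The function $\ell(y) = \log{|y|}$ belongs to $W^{2,1}_\loc(\RR^3)$, and
\[
|D\Pi(y)\xi|^2 = \frac{|\xi|^2}{|y|^2} - \frac{(y \cdot \xi)^2}{|y|^4} = \frac12 \big( D^2\ell(y)[\xi,\xi] + |\xi|^2 \Delta\ell(y) \big).
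\]
The left-hand side of \eqref{3.2} is therefore $\frac12 ( D^2F[\xi,\xi] + |\xi|^2 \Delta F )$, where $F = \ell * \mu$. By rotation invariance on $S^3$, the integral $\int \log{|\hat y - \hat a|}\, d\mu(a)$ does not depend on $y$. In view of \eqref{3.1}, $F(y) = \frac12 \log{(1 + |y|^2)}$ up to a constant. Hence
\[
D^2F[\xi,\xi] = \frac{(1 + |y|^2)|\xi|^2 - 2 (y \cdot \xi)^2}{(1 + |y|^2)^2} \quad \text{and} \quad \Delta F = \frac{3 + |y|^2}{(1 + |y|^2)^2},
\]
which gives \eqref{3.2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmE}]
Replacing $\varphi$ by its distance to $\pi\mathbb{Z}$, we may suppose that $0 \le \varphi \le \frac{\pi}{2}$. For $a \in \RR^3$, let
\[
w_a = \cos\varphi \; u - \sin\varphi \; a.
\]
Then $|\nabla w_a|^2 \le C (1 + |a|^2)(|\nabla u|^2 + |\nabla\varphi|^2)$. Where $\varphi > 0$, set $y = \cot\varphi \; u$. We have $w_a = \sin\varphi \, (y - a)$ and $\sin^2\varphi = (1 + |y|^2)^{-1}$, whence
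\[
\frac{1 + |a|^2}{|w_a|^2} = \frac{4}{|\hat y - \hat a|^2}.
\]
This identity remains true where $\varphi = 0$, with $\hat y$ the pole of the projection. The integral of its right-hand side with respect to $\mu$ is a finite constant. By Fubini's theorem, for almost every $a$ we have $w_a \neq 0$ a.e.\ and $|\nabla w_a|/|w_a| \in L^2_\loc(\Omega)$. Letting $\delta \to 0$ in $w_a/(|w_a|^2 + \delta)^{1/2}$, we see that $\Pi(w_a) \in W^{1,2}_\loc(\Omega;S^2)$ and that its gradient is given by the chain rule.

On the set $\{\varphi = 0\}$ we have $\Pi(w_a) = u$, so that $\nabla\Pi(w_a) = \nabla u$ and $\nabla\varphi = 0$ a.e.\ there. On the set $\{\varphi > 0\}$,
\[
\partial_j \Pi(w_a) = D\Pi(y-a)\xi_j, \quad \text{where} \quad \xi_j = \cot\varphi \; \partial_j u - \frac{\partial_j\varphi}{\sin^2\varphi} \, u.
\]
Since $u \cdot \partial_j u = 0$, Lemma~\ref{lemma3.1} yields
\[
\int_{\RR^3} |\nabla\Pi(w_a)|^2 \, d\mu(a) = (1 - \sin^4\varphi) |\nabla u|^2 + 2 |\nabla\varphi|^2 \quad \text{a.e.\ in } \Omega.
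\]
We now apply \eqref{1.1} with $v = \Pi(w_a)$ and integrate with respect to $\mu$.
\end{proof}

\begin{rem}\label{rem3.1}
\rm
Taking $\varphi = \frac{\pi}{2}$ on $B_r(x)$, we recover the estimate $\Theta_u(x,r) \le C(N)$ of \cite{HKL} whenever $B_{2r}(x) \subset \Omega$. The energy bound required in $(P_2)$ is thus automatic.
\end{rem}

\section{Testing $u$ along singular rays}\label{sec4}

We first show that a homogeneous minimizer cannot have a corner or a crossing.

\begin{prop}\label{prop4.1}
Let $u(x) = \omega(x/|x|)$ be a minimizer in $\RR^4$. If $p$ and $q$ are distinct points of $S(\omega)$, then $q = -p$.
\end{prop}

\begin{proof}
The function
\[
G_p = \frac{\pi - \theta_p}{\pi \sin\theta_p}
\]
is smooth and positive in $S^3 \setminus \{p\}$. It satisfies $-\Delta G_p + G_p = 4\pi\delta_p$ on $S^3$, and $G_p = \frac{1}{\theta_p} - \frac{1}{\pi} + O(\theta_p)$ near $p$. Let $G = G_p + G_q$, and note that $G \in L^2(S^3)$.

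Suppose that the distance $\vartheta$ between $p$ and $q$ is less than $\pi$. Then $\pi - \vartheta > \sin\vartheta$, that is, $G_p(q) = G_q(p) > \frac{1}{\pi}$. We can thus find $b > 0$ and $r_1 > 0$ such that
\begin{equation}\label{4.1}
G \ge \frac{1}{\theta_p} + b \quad \text{in } D_{r_1}(p) \qquad \text{and} \qquad G \ge \frac{1}{\theta_q} + b \quad \text{in } D_{r_1}(q).
\end{equation}
We take $r_1$ so small that these balls are disjoint and that \eqref{2.1} holds at $p$ and at $q$ for $r \le r_1$.

Given a nonnegative function $f \in C_0^\infty(0,\infty)$ and a small $\eps > 0$, we shall apply Theorem~\ref{thmE} to
\begin{equation}\label{4.2}
\varphi(r\sigma) = \arctan{\big( \eps f(r) G(\sigma) \big)} \qquad (r > 0,\ \sigma \in S^3).
\end{equation}
We begin by estimating both sides on a fixed sphere, where $\tau = \eps f(r) \in (0,1]$ is a constant.

For the left-hand side, let
\[
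\psi(s) = \sin^4{(\arctan s)} = \frac{s^4}{(1+s^2)^2}.
\]
Then $\psi'(s) = 4s^3 (1 + s^2)^{-3}$, and
\begin{equation}\label{4.3}
\int_0^\infty \frac{\psi'(s)}{s} \, ds = \frac{\pi}{4}, \qquad \int_0^\infty \frac{\psi'(s)}{s^2} \, ds = 1, \qquad \int_0^\infty \frac{\psi'(s)}{s^3} \, ds < \infty.
\end{equation}
Let $\kappa = b + 1/r_1$. If $s \ge \kappa\tau$, then by \eqref{4.1} the set $\{\tau G > s\}$ contains the balls of radius $\rho = \tau/(s - b\tau) \le r_1$ about $p$ and $q$. Since $\frac{\tau}{s} + \frac{b\tau^2}{s^2} \le \rho \le C\frac{\tau}{s}$, estimate \eqref{2.1} gives
\[
\int_{\{\tau G > s\}} |\nabla\omega|^2 \ge 16\pi \sin\rho \ge 16\pi \Big( \frac{\tau}{s} + \frac{b\tau^2}{s^2} - C \frac{\tau^3}{s^3} \Big).
\]
We multiply by $\psi'(s)$ and integrate over $(\kappa\tau,\infty)$. As $\psi'(s) \le 4s^3$, extending the integral of the right-hand side to $(0,\infty)$ produces an error of order $\tau^4$. By \eqref{4.3},
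\begin{equation}\label{4.4}
\int_{S^3} \psi(\tau G) |\nabla\omega|^2 \ge 4\pi^2\tau + 16\pi b \tau^2 - C\tau^3.
\end{equation}

For the right-hand side, let $K(s) = \int_0^s (1 + t^2)^{-2} \, dt$, so that $K(\infty) = \frac{\pi}{4}$. We integrate by parts outside small balls about $p$ and $q$ and use the equation for $G$. This gives
\begin{equation}\label{4.5}
\begin{split}
\int_{S^3} |\nabla \arctan{(\tau G)}|^2 & = \tau \int_{S^3} \nabla G \cdot \nabla \big( K(\tau G) \big)\\
& = 2\pi^2\tau - \tau \int_{S^3} G \, K(\tau G).
\end{split}
\end{equation}
We also have $|\partial_r\varphi| \le \eps |f'| G$. The function $\varphi$ is thus bounded, smooth outside two rays, and has a square integrable gradient; hence it belongs to $W^{1,2}(\RR^4)$.

We now insert \eqref{4.4} and \eqref{4.5} in \eqref{1.5}. The term $4\pi^2\eps \int f r \, dr$ appears on both sides. After removing it and dividing by $\eps^2$, we are left with
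\[
\int_0^\infty \Big( 16\pi b f^2 - C\eps f^3 + \frac{2f}{\eps} \int_{S^3} G \, K(\eps f G) \Big) r \, dr \le 2 \|G\|_{L^2}^2 \int_0^\infty |f'|^2 r^3 \, dr.
\]
Since $0 \le K(s) \le s$ and $K'(0) = 1$, dominated convergence as $\eps \to 0$ yields
\[
\Big( 1 + \frac{8\pi b}{\|G\|_{L^2}^2} \Big) \int_0^\infty f^2 r \, dr \le \int_0^\infty |f'|^2 r^3 \, dr.
\]
But for $f(r) = \chi(\log r)/r$ the quotient $\int |f'|^2 r^3 \, dr \big/ \int f^2 r \, dr$ equals $1 + \int |\chi'|^2 \big/ \int \chi^2$, which can be made arbitrarily close to $1$. This contradicts $b > 0$.
\end{proof}

When the two rays are opposite, the argument above is borderline and gives rigidity:

\begin{prop}\label{prop4.2}
Let $u(x) = \omega(x/|x|)$ be a minimizer in $\RR^4$. If $S(\omega) = \{p,-p\}$, then $u$ is equivalent to $v_*$.
\end{prop}

\begin{proof}
After a rotation, $S(u) = \{x' = 0\}$. Let $s = |x'|$. The spheres on which $s$ and $x_4$ are constant are homotopic to $\partial D_r(p)$ in $\RR^4 \setminus S(u)$. By Lemma~\ref{lemma2.1}, $u$ has degree $\pm 1$ on each of them, and so its tangential energy there is at least $8\pi$. If $\varphi$ only depends on $(s,x_4)$, it thus follows from \eqref{1.5} that
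\begin{equation}\label{4.6}
\int_{\RR^4} \sin^4\varphi \, |\partial_4 u|^2 \le 8\pi \int_\RR \int_0^\infty \big( s^2 |\nabla\varphi|^2 - \sin^4\varphi \big) \, ds \, dx_4.
\end{equation}
Take $\varphi = \arctan{(\zeta/s)}$, where $\zeta = \zeta(s,x_4)$ belongs to $C_0^\infty(\RR^2)$. Then
\[
\cos^2\varphi \, \nabla\zeta = s \nabla\varphi + \sin\varphi \cos\varphi \, \nabla s.
\]
In particular $s\nabla\varphi$ is bounded, so that $\varphi \in W^{1,2}(\RR^4)$. Taking squares, we find
\[
s^2 |\nabla\varphi|^2 - \sin^4\varphi = \cos^4\varphi \, |\nabla\zeta|^2 - \partial_s (s \sin^2\varphi).
\]
The right-hand side of \eqref{4.6} is therefore at most $8\pi \int_{\RR^2} |\nabla\zeta|^2$. In the plane, this quantity can be made arbitrarily small with $\zeta = 1$ on any given compact set. Hence $\partial_4 u = 0$, and we conclude by $(P_3)$ and Theorem~\ref{thmBCL}.
\end{proof}

\section{Testing $u$ at an isolated singularity}\label{sec5}

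A smooth map $\omega$ with values into $S^2$ is \emph{horizontally conformal} if, at every point, the two eigenvalues of $d\omega \, d\omega^*$ on $T_\omega S^2$ are equal. We need the following classification:

\begin{thm}[Baird-Wood~\cite{BW}]\label{thm5.1}
If $\omega : S^3 \to S^2$ is smooth, nonconstant, harmonic and horizontally conformal, then $\omega = g \circ h \circ Q$, where $Q \in O(4)$ and $g : S^2 \to S^2$ is holomorphic or antiholomorphic.
\end{thm}

\begin{prop}\label{prop5.1}
Let $u(x) = \omega(x/|x|)$ be a nonconstant minimizer in $\RR^4$. If $S(\omega) = \emptyset$, then $u$ is equivalent to $v_0$.
\end{prop}

\begin{proof}
For every smooth field $\xi$ orthogonal to $u$, with compact support in $\RR^4 \setminus \{0\}$, the second variation
\[
\mathcal{Q}(\xi) = \int_{\RR^4} \big( |\nabla\xi|^2 - |\nabla u|^2 |\xi|^2 \big)
\]
is nonnegative. Let $\zeta \in C_0^\infty(\RR^4 \setminus \{0\})$ and write $u_j = \partial_j u$. Differentiating the equation $-\Delta u = |\nabla u|^2 u$, one gets $\mathcal{Q}(\zeta u_j) = \int |\nabla\zeta|^2 |u_j|^2$. Moreover, $|u \times u_j| = |u_j|$ and
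\[
\sum_j \big( |\nabla(u \times u_j)|^2 - |\nabla u_j|^2 \big) = \sum_{j,k} \big( |u_j \times u_k|^2 - (u_j \cdot u_k)^2 \big) = -(\lambda_1 - \lambda_2)^2,
\]
where $\lambda_1, \lambda_2$ are the eigenvalues of $du \, du^*$ on $T_uS^2$. From $\sum_j \mathcal{Q}(\zeta \, u \times u_j) \ge 0$ we obtain
\[
\int_{\RR^4} \zeta^2 (\lambda_1 - \lambda_2)^2 \le \int_{\RR^4} |\nabla\zeta|^2 |\nabla u|^2.
\]
For $\zeta = \chi(\log{|x|})$, this reads $\int_\RR \chi^2 \int_{S^3} (\lambda_1 - \lambda_2)^2 \le \int_\RR |\chi'|^2 \int_{S^3} |\nabla\omega|^2$. As $\chi$ is arbitrary, $\lambda_1 = \lambda_2$. By Theorem~\ref{thm5.1}, we may thus suppose that $\omega = g \circ h$, where $g$ is holomorphic of degree $d \ge 1$. If $J_g$ denotes the Jacobian determinant of $g$, then
\begin{equation}\label{5.1}
|\nabla\omega|^2 = 8 \, J_g \circ h \qquad \text{and} \qquad \int_{S^3} |\nabla\omega|^2 = 16\pi^2 d.
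\end{equation}

Let $\varphi_0(x) = \arccot{|x|^2}$. Since $\varphi_0 = O(|x|^{-2})$ and $\nabla\varphi_0 = O(|x|^{-3})$, a truncation shows that \eqref{1.5} holds for every $\varphi \in \varphi_0 + C_0^\infty(\RR^4)$. We compute
\begin{align*}
\int_{\RR^4} \sin^4\varphi_0 \, |\nabla u|^2 & = 16\pi^2 d \int_0^\infty \frac{r \, dr}{(1 + r^4)^2} = 2\pi^3 d,\\
2 \int_{\RR^4} |\nabla\varphi_0|^2 & = 16\pi^2 \int_0^\infty \frac{r^5 \, dr}{(1 + r^4)^2} = 2\pi^3.
\end{align*}
Hence $d = 1$, and $\varphi_0$ achieves equality in \eqref{1.5}. It must then satisfy the Euler-Lagrange equation
\[
-\Delta\varphi_0 = \sin^3\varphi_0 \cos\varphi_0 \, |\nabla u|^2 \quad \text{in } \RR^4 \setminus \{0\}.
\]
As $\varphi_0$ is radial, $|\nabla\omega|$ is constant. By \eqref{5.1}, $J_g = 1$, and so $g$ is an isometry.
\end{proof}

\section{A first order equation}\label{sec6}

From now on we identify $\RR^4$ with the quaternions $\HH$ and $\RR^3$ with $\Im\HH$. After orthogonal changes of coordinates,
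\[
h(x) = x \, i \, \overline x \qquad \text{and} \qquad v_*(x) = \Pi(\Im x).
\]
We have $dh(\xi) = 2 \Im{(\xi \, i \, \overline x)}$. Thus, for $x \neq 0$, the kernel of $dh$ is spanned by $xi$, and $dh$ is a similarity of ratio $2|x|$ on the orthogonal complement. The fibers of $h$ are the circles $\{x e^{it}\}$, of length $2\pi|x|$. By the coarea formula,
\begin{equation}\label{6.1}
\int_{h^{-1}(U)} |\nabla(v \circ h)|^2 = \pi \int_U |\nabla v|^2
\end{equation}
for every open set $U \subset \RR^3$. Since a point is removable for bounded maps of finite energy, $v \mapsto v \circ h$ is a bijection from $W^{1,2}_\loc(\RR^3;S^2)$ onto the set of maps in $W^{1,2}_\loc(\RR^4;S^2)$ which are constant on these circles. In particular, $v_a \in W^{1,2}_\loc(\RR^4;S^2)$.

Given $y \in S^2$, left multiplication by $y$ is an orthogonal complex structure on $\HH$. It commutes with the orthogonal projection $P_y$ of $\HH$ onto $T_yS^2 = \{1,y\}^\perp$, and it acts on this plane as $\eta \mapsto y \times \eta$. From the formula for $dh$ we get
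\begin{equation}\label{6.2}
P_y \, dh(y\xi) = y \, P_y \, dh(\xi) \quad \forall \xi \in \HH.
\end{equation}
For $v \in W^{1,2}_\loc(\RR^4;S^2)$, let
\[
\dbar v(\xi) = dv(v\xi) - v \, dv(\xi).
\]
The equation $\dbar v = 0$ is familiar from the theory of orthogonal complex structures; see Salamon-Viaclovsky~\cite{SV}. The next lemma follows Lin's proof~\cite{Lin} of the minimality of $x/|x|$.

\begin{lemma}\label{lemma6.1}
If $u, v \in W^{1,2}_\loc(\RR^4;S^2)$ agree outside a compact subset of a bounded open set $U$, then
\begin{equation}\label{6.3}
\int_U \big( |\dbar v|^2 - |\dbar u|^2 \big) = 2 \int_U \big( |\nabla v|^2 - |\nabla u|^2 \big).
\end{equation}
Moreover, $\dbar v_* = 0$ and $\dbar v_a = 0$. In particular, $v_*$ and $v_a$ are minimizers.
\end{lemma}

\begin{proof}
Let $(e_0,e_1,e_2,e_3) = (1,i,j,k)$. Expanding the square,
\[
|\dbar v|^2 = 2 |\nabla v|^2 - 2 \sum_{m=0}^3 v \cdot \big( dv(e_m) \times dv(v e_m) \big).
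\]
We write $v e_m = \sum_{\alpha=1}^3 v^\alpha e_\alpha e_m$. Since the vector product of two vectors of $T_vS^2$ is parallel to $v$, the last sum equals
\[
\sum_{m=0}^3 \sum_{\alpha=1}^3 e_\alpha \cdot \big( dv(e_m) \times dv(e_\alpha e_m) \big).
\]
This is a linear combination, with constant coefficients, of $2 \times 2$ minors of $dv$. Its integral over $U$ is therefore the same for $u$ and for $v$, which proves \eqref{6.3}. Finally,
\[
dv_* = \frac{P_{v_*}}{|\Im x|} \qquad \text{and} \qquad dv_a = \frac{P_{v_a} \, dh}{|h - a|},
\]
so that $\dbar v_* = 0$ and, by \eqref{6.2}, $\dbar v_a = 0$.
\end{proof}

Conversely, solutions which are close enough to $v_0$ at infinity inherit its symmetry:

\begin{lemma}\label{lemma6.2}
Let $u \in W^{1,2}_\loc(\RR^4;S^2)$ be such that $\dbar u = 0$. If $u - v_0 = O(|x|^{-2})$ and $\nabla u = O(|x|^{-1})$ at infinity, then $u = v \circ h$ for some $v \in W^{1,2}_\loc(\RR^3;S^2)$.
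\end{lemma}

\begin{proof}
Let $\beta$ be the pullback by $u$ of the area form of $S^2$. We have $u^1\beta = du^2 \wedge du^3$, and similarly for the other components. The three forms $u^\alpha\beta$ are thus closed in the sense of distributions. Given $\zeta \in C_0^\infty(\RR^4)$, we test them against the components of the $1$-form $\zeta^2 \, h \times dh$, and we obtain
\begin{equation}\label{6.4}
\int_{\RR^4} \beta \wedge \big( \zeta^2 \gamma + \zeta \, d\zeta \wedge \lambda \big) = 0,
\end{equation}
where $\gamma(\xi,\xi') = u \cdot \big( dh(\xi) \times dh(\xi') \big)$ and $\lambda(\xi) = (u \times h) \cdot P_u \, dh(\xi)$.

At almost every point where $du \neq 0$, the map $du$ is complex linear for the structure defined by $u$. Its kernel thus has an orthonormal basis $(\xi, u\xi)$. If $\HH$ carries the orientation common to these complex structures, then
\[
\beta \wedge \gamma' = \tfrac12 |\nabla u|^2 \, \gamma'(\xi,u\xi) \, dx
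\]
for every $2$-form $\gamma'$. Let $A = |P_u \, dh(\xi)|$. By \eqref{6.2}, $A$ does not depend on the choice of $\xi$, and
\[
\gamma(\xi,u\xi) = A^2, \qquad |(d\zeta \wedge \lambda)(\xi,u\xi)| \le 2 |\nabla\zeta| \, |u \times h| \, A.
\]
Observe that $u \times h = (u - v_0) \times h$ is bounded. From \eqref{6.4} and the Cauchy-Schwarz inequality,
\[
\int_{\RR^4} \zeta^2 A^2 |\nabla u|^2 \le C \int_{\RR^4} |\nabla\zeta|^2 |\nabla u|^2.
\]
For a logarithmic cutoff between $B_R$ and $B_{R^2}$, the right-hand side is $O(1/\log R)$. Hence $A |\nabla u| = 0$ a.e.

Wherever $du \neq 0$, the two planes $\ker du$ and $\ker{(P_u \, dh)}$ therefore coincide, up to a null set of points. The second one contains $xi$. Thus $du(xi) = 0$ a.e., which means that $u$ is constant on the fibers of $h$.
\end{proof}

\section{Expanding $u$ near infinity}\label{sec7}

We now establish the decay required in Lemma~\ref{lemma6.2}. The scheme is the one of Allard-Almgren~\cite{AA} for integrable cones; see also \cite[Chapter~3]{Sim96}.

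\begin{prop}\label{prop7.1}
Let $u$ be a minimizer in $\RR^4$. Suppose that every limit of $u(Rx)$ along a sequence $R \to \infty$ is equivalent to $v_0$. Then, after replacing $u$ by an equivalent map,
\begin{equation}\label{7.1}
|u - v_0| + |x| \, |\nabla u - \nabla v_0| = O(|x|^{-2}) \quad \text{as } |x| \to \infty.
\end{equation}
\end{prop}

Let $E(\omega) = \int_{S^3} |\nabla\omega|^2$, and let $L$ be the Jacobi operator of $h : S^3 \to S^2$. It acts on fields $w$ orthogonal to $h$, and its quadratic form is $\int_{S^3} (|\nabla w|^2 - 8|w|^2)$. We need the bottom of its spectrum, which is known from Urakawa~\cite{Ura}.

\begin{lemma}\label{lemma7.1}
The only eigenvalues of $L$ below $3$ are $-1$ and $0$. The kernel of $L + 1$ consists of the fields $dh(\nabla\ell)$, where $\ell$ is the restriction to $S^3$ of a linear function. The kernel of $L$ is the tangent space at $h$ of a smooth family of harmonic maps of energy $16\pi^2$.
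\end{lemma}

\begin{proof}
Write $w(\sigma) = \sigma f(\sigma) j \, \overline\sigma$, where $f : S^3 \to \CC$, and let $X$ be the vector field $\sigma \mapsto \sigma i$. The derivative of $w$ in the direction $\sigma e_\alpha$ is $\sigma \big( df(\sigma e_\alpha) j + [e_\alpha, fj] \big) \overline\sigma$. We have $[i,fj] = 2ifj$, while $[j,fj]$ and $[k,fj]$ are real multiples of $i$ whose squared norms add up to $4|f|^2$. In terms of $f$, it follows that
\[
L = -\Delta - 4iX.
\]
On spherical harmonics of degree $n$, the operator $-iX$ has eigenvalues $m = -n, -n+2, \dots, n$, each of complex multiplicity $n+1$. The eigenvalues of $L$ are thus $n(n+2) + 4m$. We find $-1$ for $(n,m) = (1,-1)$, with real multiplicity $4$, and $0$ for $(n,m) = (0,0)$ and $(2,-2)$, with real multiplicities $2$ and $6$. The other eigenvalues are at least $3$.

The derivatives $\partial_e v_0$ are Jacobi fields of homogeneity $-1$. Their restrictions $dh(\nabla\ell)$ to $S^3$ hence form a subspace of $\ker{(L+1)}$, which has dimension $4$ because $v_0$ has no direction of invariance. Finally, the maps $\sigma \mapsto g(\sigma y \overline\sigma)$, where $y \in S^2$ and $g$ is a M\"obius transformation, are harmonic with energy $16\pi^2$. Variations of $y$ give the eigenspace $(0,0)$, and variations of $g$ give the eigenspace $(2,-2)$.
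\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop7.1}]
Let $\omega(t,\sigma) = u(e^t\sigma)$. We denote by a dot the derivative in $t$, and by $\|\cdot\|$ the norm of $L^2(S^3)$. The limits of $u(Rx)$ are homogeneous by $(P_1)$. By $(P_2)$, the map $\omega$ is then smooth for large $t$, with bounded derivatives of all orders. Moreover, $\dot\omega \to 0$, and $\omega(t)$ approaches the set $\{ R \circ h \circ Q \ ;\ R \in O(3),\ Q \in O(4) \}$ in every $C^k$ norm. The equation satisfied by $u$ becomes
\begin{equation}\label{7.2}
\ddot\omega + 2\dot\omega + \Delta\omega + \big( |\dot\omega|^2 + |\nabla\omega|^2 \big) \omega = 0.
\end{equation}

\medskip
\noindent
\textit{Step 1.}\/ $\omega(t)$ converges exponentially fast.

\smallskip
By \eqref{7.2}, the derivative of $E(\omega) - \|\dot\omega\|^2$ is $4\|\dot\omega\|^2$. Thus,
\[
W(t) := 4 \int_t^\infty \|\dot\omega\|^2 = 16\pi^2 - E(\omega(t)) + \|\dot\omega(t)\|^2.
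\]
By the last assertion of Lemma~\ref{lemma7.1}, the Hessian of $E$ is nondegenerate in the directions normal to a manifold of critical points through $h$. In this situation the \L ojasiewicz inequality holds with the optimal exponent \cite[Chapter~3]{Sim96}: near $h$, the quantity $|E - 16\pi^2|$ is bounded by a constant times the squared $L^2$ norm of the tension field. Using \eqref{7.2}, we get $W \le C (\|\dot\omega\|^2 + \|\ddot\omega\|^2)$.

On the other hand, $\dot\omega$ solves the linear elliptic system obtained by differentiating \eqref{7.2}. Hence the squares of $\dot\omega$ and of its derivatives at time $t$ are controlled by $W(t-1) - W(t+1)$. It follows that
\[
W(t+1) \le W(t) \le C \big( W(t-1) - W(t+1) \big).
\]
Therefore $W$ decays exponentially, and so do $\dot\omega$ and its derivatives. Passing to an equivalent map, we may suppose that the limit of $\omega(t)$ is $h$.

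\medskip
\noindent
\textit{Step 2.}\/ The leading term.

\smallskip
In what follows, decay estimates are meant for all derivatives. Write $\omega = w + (1 - |w|^2)^{1/2} h$, with $w$ orthogonal to $h$. Projecting \eqref{7.2}, we obtain
\begin{equation}\label{7.3}
\ddot w + 2\dot w - Lw = F,
\end{equation}
where $F = O(e^{-2\gamma t})$ whenever $w = O(e^{-\gamma t})$ with $\gamma > 0$.

Suppose that $F = O(e^{-\delta t})$, with $\delta \in (0,3) \setminus \{1,2\}$. The norm $y(t)$ of the component of $w$ on the eigenvalues $\ge 3$ satisfies $\ddot y + 2\dot y - 3y \ge -Ce^{-\delta t}$ in the weak sense. By the maximum principle, $y = O(e^{-\delta t})$. On the eigenvalues $-1$ and $0$, equation \eqref{7.3} is an ordinary differential equation, with homogeneous solutions $e^{-t}, te^{-t}$ and $1, e^{-2t}$ respectively. By variation of constants and elliptic estimates,
\begin{equation}\label{7.4}
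w = (w_0 + t w_1) e^{-t} + w_2 e^{-2t} + O(e^{-\delta t}),
\end{equation}
where $w_0, w_1 \in \ker{(L+1)}$ and $w_2 \in \ker L$. Starting from Step~1 and applying this finitely many times, we arrive at \eqref{7.4} with $\delta = \frac32$.

\medskip
\noindent
\textit{Step 3.}\/ Removing $w_1$ and $w_0$.

\smallskip
Let $\ell(\sigma) = e \cdot \sigma$. The flux through large spheres of the vector field in $(P_1)$ vanishes; that is,
\[
\int_{S^3} \big( |\nabla\omega|^2 - |\dot\omega|^2 \big) \ell = 2 \int_{S^3} \dot\omega \cdot d\omega(\nabla\ell).
\]
Since $\nabla^2\ell = -\ell \, \mathrm{Id}$, an integration by parts and \eqref{7.2} give
\[
\int_{S^3} |\nabla\omega|^2 \ell = -2 \int_{S^3} \Delta\omega \cdot d\omega(\nabla\ell) = 2 \int_{S^3} (\ddot\omega + 2\dot\omega) \cdot d\omega(\nabla\ell).
\]
Consequently,
\[
2 \int_{S^3} (\ddot\omega + \dot\omega) \cdot d\omega(\nabla\ell) = \int_{S^3} |\dot\omega|^2 \ell.
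\]
We multiply by $e^t$ and let $t \to \infty$. By Step~2, $\int_{S^3} w_1 \cdot dh(\nabla\ell) = 0$ for every $\ell$, and Lemma~\ref{lemma7.1} implies that $w_1 = 0$.

By the same lemma, $w_0 e^{-t} = \partial_e v_0$ for some $e \in \RR^4$. After replacing $u$ by $u(\cdot - e)$, we thus have $w = O(e^{-3t/2})$. A last application of \eqref{7.4}, with $\delta = \frac52$, yields $w = O(e^{-2t})$. This is \eqref{7.1}.
\end{proof}

\section{Proof of Theorem~\ref{thmA}}\label{sec8}

The maps $v_*$ and $v_0$ are minimizers by Lemma~\ref{lemma6.1}. Conversely, let $u(x) = \omega(x/|x|)$ be a nonconstant minimizer in $\RR^4$. The set $S(\omega)$ cannot consist of a single point $p$: otherwise $\omega$ would be continuous on the ball $S^3 \setminus D_r(p)$, and it would have degree zero on $\partial D_r(p)$, against Lemma~\ref{lemma2.1}. By Proposition~\ref{prop4.1}, $S(\omega)$ is then either a pair of antipodal points or empty. Proposition~\ref{prop4.2} applies in the first case and Proposition~\ref{prop5.1} in the second. \qed

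\medskip
Corollary~\ref{corD} follows from Theorem~\ref{thmA}, from $(P_3)$, and from $(P_4)$ with $j = N-5$.

\section{Proof of Theorem~\ref{thmB}}\label{sec9}

In view of Lemma~\ref{lemma6.1}, we only have to prove the direct implication. Let $u$ be a nonconstant minimizer in $\RR^4$. By Remark~\ref{rem3.1} and $(P_1)$, the limit
\[
\Theta_\infty = \lim_{r \to \infty} \Theta_u(x,r)
\]
is finite and positive, and it does not depend on $x$. By $(P_1)$ and $(P_2)$, the limits of $u(Rx)$ along sequences $R \to \infty$ are homogeneous minimizers with energy $\Theta_\infty$ in the unit ball. This energy is $4\pi^2$ for $v_*$ and $8\pi^2$ for $v_0$. Theorem~\ref{thmA} thus leaves two possibilities.

\medskip
\noindent
\textit{Case 1.}\/ $\Theta_\infty = 4\pi^2$.

\smallskip
The limits are equivalent to $v_*$. By $(P_2)$, $u$ is smooth and has degree $\pm 1$ on some large two-dimensional sphere. It must therefore have a singular point $x_0$. Theorem~\ref{thmA}, applied to a tangent map at $x_0$, gives $\Theta_u(x_0,r) \ge 4\pi^2$ for every $r > 0$. Hence $\Theta_u(x_0,\cdot)$ is constant, $u$ is homogeneous about $x_0$, and $u$ is equivalent to $v_*$.

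\medskip
\noindent
\textit{Case 2.}\/ $\Theta_\infty = 8\pi^2$.

\smallskip
By Proposition~\ref{prop7.1}, we may suppose that \eqref{7.1} holds. Let $\zeta \in C_0^\infty(B_2)$ be equal to $1$ on $B_1$. For large $R$, set
\[
u_R = \Pi\big( u + \zeta(\cdot/R)(v_0 - u) \big).
\]
Since $\dbar v_0 = 0$, we have $\dbar u_R = 0$ in $B_R$ and, by \eqref{7.1}, $|\dbar u_R| \le CR^{-3}$ in $B_{2R} \setminus B_R$. As $u$ is a minimizer, \eqref{6.3} implies that
\[
\int_{B_{2R}} |\dbar u|^2 \le \int_{B_{2R}} |\dbar u_R|^2 \le \frac{C}{R^2}.
\]
Thus $\dbar u = 0$, and $u = v \circ h$ by Lemma~\ref{lemma6.2}. It follows from \eqref{6.1} that $v$ is a nonconstant minimizer in $\RR^3$. By Theorem~\ref{thmAL}, $v(y) = Q \, \Pi(y-a)$ for some $Q \in O(3)$ and $a \in \RR^3$. In other words, $u = Q \circ v_a$. \qed

\section{Proof of Theorem~\ref{thmC}}\label{sec10}

All tangent maps at a given point $x_0 \in S(u)$ have the same energy in the unit ball. By Theorem~\ref{thmA}, either they are all equivalent to $v_0$ or they are all equivalent to $v_*$. In the first case they are smooth on $S^3$, and $(P_2)$ shows that $x_0$ is isolated in $S(u)$. The points of the second kind thus form a relatively closed subset of $\Omega$, which is a submanifold of dimension one by Theorem~\ref{thm2.1}. This proves the first part of the statement.

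To obtain \eqref{1.4}, we write $d(x) = \dist(x,\partial\Omega)$ and we use the following:

\medskip
\noindent
\textit{Claim.}\/ There is a universal constant $c_0 > 0$ such that, if $x, y \in S(u)$ and $0 < |x-y| \le c_0 \, d(x)$, then some $z \in S(u)$ satisfies
\[
\max{\big\{ |z-x|, |z-y| \big\}} \le \tfrac34 |x-y|.
\]

\smallskip
Suppose that this fails. After rescaling, we find minimizers $u_n$ in $B_n$ and a unit vector $e$ such that $0, e \in S(u_n)$, while no point of $S(u_n)$ is within distance $\frac34$ of both. By Remark~\ref{rem3.1} and $(P_2)$, a subsequence converges to a minimizer $u_\infty$ in $\RR^4$, and $0, e \in S(u_\infty)$. By Theorem~\ref{thmB}, $S(u_\infty)$ is a line or a round circle. Let $z$ be the midpoint of a shortest arc of $S(u_\infty)$ joining $0$ to $e$. Then
\[
|z| = |z - e| \le \tfrac{1}{\sqrt2} < \tfrac34.
\]
Consider a small three-dimensional ball centered at $z$ and normal to $S(u_\infty)$. On its boundary, $u_\infty$ is smooth and has degree $\pm 1$. By $(P_2)$, the same is true of $u_n$ for large $n$. Hence $u_n$ has a singular point in this ball, which is a contradiction. The claim is proved.

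\medskip
Let $c = \min{\{\frac{c_0}{2}, \frac18\}}$, and let $x, y \in S(u)$ be such that $0 < |x-y| < c \, d(x)$. We set $\gamma(0) = x$ and $\gamma(1) = y$, and we define $\gamma$ on the dyadic rationals of $[0,1]$ by inserting, at each generation, a point given by the claim between any two consecutive ones. Consecutive points of generation $n$ are at distance at most $(\frac34)^n |x-y|$. All points thus remain within distance $4|x-y| < \frac12 d(x)$ of $x$, so that the claim applies at every stage. The same bound shows that $\gamma$ is uniformly continuous. It therefore extends to a path in $S(u)$ joining $x$ to $y$, and these points lie in the same connected component. \qed

\end{document}
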